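# There is no finitely presented Dehn monster

Claude

*Autonomous unpublished manuscript*

**Abstract.** A finitely generated group is *algorithmically finite* if no algorithm writes down infinitely many pairwise distinct elements of it. Myasnikov and Osin constructed infinite recursively presented groups with this property, called them *Dehn monsters*, and asked whether one can be finitely presented. We show that the answer is no. The main step is that every Dehn monster has arbitrarily large finite quotients. It also follows that no Dehn monster has finite exponent or a finitely presented expansion. The method applies to associative rings and Lie rings as well. Finally, we answer positively the remaining part of a companion problem of Myasnikov and Osin on the equality problem.

## 1. Introduction

A group or ring is *recursively presented* if it is finitely generated and equality of words in the generators is computably enumerable (c.e.). For rings, "word" means ring term. A finitely generated group or ring is *algorithmically finite* if there is no computable infinite sequence of words representing pairwise distinct elements. A *Dehn monster* is an infinite, recursively presented, algorithmically finite group.

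### Previous results

Myasnikov and Osin [MO] constructed Dehn monsters using the Golod–Shafarevich theorem. They posed the following problem.

> **Problem 1.2 of [MO].** Does there exist a finitely presented Dehn monster?

Khoussainov and Miasnikov [KhM] and Klyachko and Mongush [KlM] later constructed residually finite Dehn monsters, and analogous associative algebras over finite fields. The examples of [KhM] have no finitely presented expansions, which answers a question of Bergstra–Tucker and Goncharov for these classes of structures. Andrews and Ho [AH] showed that the recursive presentations of Dehn monsters form a $\Pi^0_3$-complete set.

Two obstructions were known. A Dehn monster has no infinite finitely generated section with decidable word problem, so it is a torsion group [MO, §3.1]. Also, the finite quotients of a finitely presented group can be enumerated, so a finitely presented Dehn monster could have only finitely many of them. These arguments do not exclude a torsion group with few finite quotients. To my knowledge, the problem has remained open.

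### New results

**Theorem A.** *Every Dehn monster has arbitrarily large finite quotients. The same holds for every infinite, recursively presented, algorithmically finite associative ring or Lie ring.*

**Theorem B.** *There is no finitely presented Dehn monster. That is, for every infinite finitely presented group, some algorithm writes an infinite sequence of words representing pairwise distinct elements.*

*More generally, no Dehn monster, and no ring as in Theorem A, has a finitely presented expansion.*

Expansions are defined in Section 6. The second statement extends the conclusion of [KhM] from particular examples to all Dehn monsters. It also covers finite presentations within any finitely based variety of groups, and finitely presented associative and Lie algebras over finite fields.

**Corollary C.** *No Dehn monster has finite exponent.*

Myasnikov and Osin also posed a weaker version of their problem [MO, Problem 1.5]. It asks for a finitely presented group whose equality problem is (a) decidable only on negligible sets, or (b) undecidable on every generic set. Cavaleri [Ca] solved (b). Carnevale and Cavaleri [CC] then showed that every finitely generated group with undecidable word problem satisfies (b). We solve the stronger part (a), with the definitions recalled in Section 7.

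**Theorem D.** *Let $G$ be a recursively presented group with undecidable word problem and no nontrivial finite normal subgroup. For every finite generating set, the equality problem of $G$ is decidable only on negligible sets. In particular, some finitely presented group has this property.*

### Method and sources

The starting point is the orbit argument for dark equivalence relations in Bazhenov, Mustafa, San Mauro, Sorbi and Yamaleev [BMSSY, Lemmas 2.4 and 4.8], which goes back to Andrews and Sorbi [AS]. An infinite orbit of a computable map on equivalence classes would list infinitely many distinct classes. So in a dark relation all such orbits are finite.

We apply this to word maps with constants. In a Dehn monster, every orbit of such a map contains a periodic point, and a periodic point stays periodic in every quotient. Choosing the maps suitably, we obtain elements that cannot be identified with each other without killing a fixed nontrivial normal subgroup. That property has a finite certificate, so an algorithm can search for such elements.

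Iterating polynomials to reach periodic points is familiar from the theory of finite algebras [HM]. Interpolation by commutators goes back at least to Maurer and Rhodes [MR].

## 2. Two facts about dark relations

An equivalence relation $E$ on the set of words is *dark* if it has infinitely many classes but there is no computable infinite sequence of pairwise inequivalent words. An infinite finitely generated group or ring is algorithmically finite exactly when its word problem is dark.

Part (a) of the next lemma is the orbit argument. Part (b) is essentially [BMSSY, Proposition 3.1].

**Lemma 2.1.** *Let $E$ be dark.*

*(a) If a computable map $f$ on words respects $E$, then the induced map on $E$-classes has only finite forward orbits.*

*(b) If $E'\supseteq E$ is an equivalence relation with c.e. complement, then $E'$ has finitely many classes.*

*Proof.* (a) The sequence $w,f(w),f(f(w)),\dots$ is computable, so two of its terms are equivalent. Since $f$ respects $E$, the sequence of classes is eventually periodic.

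(b) Suppose $E'$ has infinitely many classes. Having chosen $w_0,\dots,w_n$, enumerate the complement of $E'$ until some word is seen to be inequivalent to all of them, and call it $w_{n+1}$. This gives a computable sequence of pairwise $E$-inequivalent words. ∎

## 3. An extension theorem

This section is purely algebraic. Let $G$ be a group and let $G[x]=G*\langle x\rangle$, with $\langle x\rangle$ infinite cyclic. Elements of $G[x]$ are called *polynomials*. For $g\in G$, let $\operatorname{ev}_g:G[x]\to G$ be the surjective homomorphism that fixes $G$ and sends $x$ to $g$. Write $f(g)=\operatorname{ev}_g(f)$, and write $f^{\circ n}$ for the $n$th iterate of the map $g\mapsto f(g)$.

Call $G$ *polynomially periodic* if the orbit $\{f^{\circ n}(g):n\ge0\}$ is finite for every $f\in G[x]$ and $g\in G$. Every orbit then contains a *periodic point*, that is, an element $h$ with $f^{\circ \ell}(h)=h$ for some $\ell\ge1$.

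For $a,b\in G$, let $\Theta(a,b)$ be the normal closure of $ab^{-1}$ in $G$. For $d\in G$, let $I_d=\ker\operatorname{ev}_d$. We use the following elementary facts.

**(F1)** $\Theta(a,b)$ is the least normal subgroup modulo which $a\equiv b$. In particular, it is symmetric in $a,b$, and $\Theta(ca,cb)=\Theta(ac,bc)=\Theta(a,b)$.

**(F2)** If $g\equiv h$ modulo a normal subgroup $K$, then $f(g)\equiv f(h)$ modulo $K$ for every polynomial $f$. Moreover, $I_d$ is the normal closure of $xd^{-1}$, so $\operatorname{ev}_g(I_d)=\Theta(g,d)$.

**(F3)** For normal subgroups $K,L$, the commutator $[K,L]$ is normal, lies in $K\cap L$, and is monotone in $K$ and $L$. If $\pi$ is a surjective homomorphism, then $\pi([K,L])=[\pi(K),\pi(L)]$.

A normal subgroup $P$ is *perfect* if $[P,P]=P$. Let $\pi$ be a surjective homomorphism, let $K_1,\dots,K_m$ be normal in its domain, and let $P$ be a perfect normal subgroup of its range. Then

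$$P\le\pi(K_i)\ \text{ for all } i\quad\Longrightarrow\quad P\le\pi(K_1\cap\dots\cap K_m).\tag{1}$$

Indeed, $\pi(K_1\cap K_2)\ge[\pi(K_1),\pi(K_2)]\ge[P,P]=P$, and the general case follows by induction.

Periodic points enter through the following observation.

**Lemma 3.1.** *Suppose that $h$ is a periodic point of a polynomial $f$, and that $f(c)=f(c')=c'$. Then $\Theta(c,c')\le\Theta(h,c)$.*

*Proof.* Let $f^{\circ\ell}(h)=h$ with $\ell\ge1$. Modulo $\Theta(h,c)$,
$$c\equiv h=f^{\circ\ell}(h)\equiv f^{\circ\ell}(c)=c'.\qquad∎$$

**Lemma 3.2.** *Let $N$ be a perfect normal subgroup of $G$. Let $Y\subseteq G$ be finite, with $N\le\Theta(y,z)$ for all distinct $y,z\in Y$. Then for every function $\tau:Y\to N$ there is a polynomial $t$ with $t|_Y=\tau$ and $t(G)\subseteq N$.*

*Proof.* Let $\widetilde N$ be the normal closure of $N$ in $G[x]$. Then $\operatorname{ev}_g(\widetilde N)=N$ for every $g\in G$.

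Fix $y\in Y$. For $z\in Y\setminus\{y\}$ we have $\operatorname{ev}_y(I_z)=\Theta(y,z)\ge N$. By (1), there is
$$t_y\in\widetilde N\cap\bigcap_{z\in Y\setminus\{y\}}I_z\qquad\text{with}\qquad t_y(y)=\tau(y).$$
Take $t=\prod_{y\in Y}t_y$, in any order. ∎

Call a normal subgroup $J$ of $G$ *admissible* if:

1. $J$ is nontrivial and perfect;
2. $J$ is the normal closure of a finite set;
3. every normal subgroup of $G$ properly contained in $J$ has infinite index in $J$.

The main example is $J=G$, where $G$ is infinite and finitely generated and has no nontrivial finite quotient.

Write $N_u=\Theta(u,1)$ for the normal closure of $u$. For a finite set $D\subseteq G$, call $u$ *$D$-good* if $u\ne1$, the subgroup $N_u$ is perfect, and
$$N_u\le\Theta(u,d)\qquad\text{for all } d\in D.$$
The last condition says that in every quotient of $G$, the image of $u$ is either trivial or outside the image of $D$.

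**Lemma 3.3.** *Let $G$ be polynomially periodic and let $J$ be admissible. Let $D\subseteq J$ be finite, with $1\in D$. Then $J=N_{u_1}\cdots N_{u_k}$ for some $D$-good elements $u_1,\dots,u_k\in J$.*

*Proof.* Let $L$ be the normal closure of the set of all $D$-good elements of $J$. By condition 2, it suffices to prove $L=J$. Suppose not. By condition 2 and Zorn's lemma, there is a normal subgroup $M$ of $G$ that is maximal subject to $L\le M<J$. We construct a $D$-good element of $J\setminus M$, which is a contradiction.

By condition 3, we can choose $g\in J\setminus DM$. Let $\pi:G[x]\to G/M$ be $\operatorname{ev}_g$ followed by the quotient map. For each $d\in D$, the subgroup $\Theta(g,d)$ lies in $J$ but not in $M$. By maximality of $M$,
$$\pi(I_d)=\Theta(g,d)M/M=J/M.$$

Put $I=\bigcap_{d\in D}I_d$. Since $J/M$ is perfect, (1) gives $\pi(I)=J/M$, and then (F3) gives $\pi([I,I])=J/M$. Choose $q\in[I,I]$ with $\pi(q)=gM$. Thus
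$$q(g)\equiv g \pmod M,\qquad q(d)=1\ \text{ for all } d\in D.$$

By (F2), the whole $q$-orbit of $g$ lies in $gM$. Let $u$ be a periodic point in this orbit. Then $u\in J\setminus M$, so in particular $u\neq1$.

Let $d\in D$. Since $q(d)=q(1)=1$, Lemma 3.1 gives $\Theta(d,1)\le\Theta(u,d)$. Hence $u\equiv d\equiv1$ modulo $\Theta(u,d)$. That is, $N_u\le\Theta(u,d)$.

It remains to show that $N_u$ is perfect. Since $1\in D$, we have $I\le I_1$. So for $y\in N_u$,
$$\operatorname{ev}_y(I)\le\Theta(y,1)\le N_u.$$
As $q\in[I,I]$, it follows that $q$ maps $N_u$ into $[N_u,N_u]$. Since $u=q^{\circ\ell}(u)$ for some $\ell\ge1$, we get $u\in[N_u,N_u]$. This subgroup is normal in $G$, so it equals $N_u$. ∎

Call a set $C\subseteq J$ *$J$-separated* if $\Theta(c,c')=J$ for all distinct $c,c'\in C$.

**Theorem 3.4 (extension theorem).** *Let $G$ be polynomially periodic, let $J$ be admissible, and let $C\subseteq J$ be finite and $J$-separated. Then there is $h\in J$ with $\Theta(h,c)=J$ for every $c\in C$.*

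*Proof.* We may assume $C\ne\emptyset$. Put $D=\{c^{-1}c':c,c'\in C\}$, so that $1\in D\subseteq J$.

*Claim.* If $u\in J$ is $D$-good and $h\in J$, then there is $h'\in J$ with
$$\Theta(h',c)\ \ge\ \Theta(h,c)\,N_u\qquad\text{for all } c\in C.\tag{2}$$

To prove the claim, note that for all $c,c'\in C$,
$$\Theta(cu,c')=\Theta(u,c^{-1}c')\ge N_u\ne1.$$
In particular, $C$ and $Cu$ are disjoint. For distinct $c,c'\in C$ we also have
$$\Theta(cu,c'u)=\Theta(c,c')=J\ge N_u.$$
So Lemma 3.2 applies to $N_u$ and $Y=C\cup Cu$. It gives a polynomial $t$ with $t(G)\subseteq N_u$ that takes the value $u$ on $C$ and the value $1$ on $Cu$.

Put $f(x)=x\,t(x)$. Then
$$f(g)\equiv g\pmod{N_u}\quad(g\in G),\qquad f(c)=f(cu)=cu\quad(c\in C).$$
Let $h'$ be a periodic point in the $f$-orbit of $h$. Then $h'\equiv h$ modulo $N_u$, so $h'\in J$. For $c\in C$, Lemma 3.1 gives
$$N_u=\Theta(c,cu)\le\Theta(h',c).$$
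Consequently $h\equiv h'\equiv c$ modulo $\Theta(h',c)$, so also $\Theta(h,c)\le\Theta(h',c)$. This proves (2).

Now take $u_1,\dots,u_k$ from Lemma 3.3. Set $h_0=1$, and obtain $h_i$ by applying the claim to $u_i$ and $h_{i-1}$. Then for every $c\in C$,
$$J\ \ge\ \Theta(h_k,c)\ \ge\ N_{u_1}\cdots N_{u_k}=J.\qquad∎$$

## 4. Dehn monsters

**Proof of Theorem A for groups.** Let $G$ be a Dehn monster. Any given polynomial acts computably on words, once its finitely many constants are replaced by words. By Lemma 2.1(a), $G$ is polynomially periodic. The orbit of $1$ under $x\mapsto xg$ is the set of powers of $g$, so $G$ is a torsion group.

Suppose the finite quotients of $G$ have bounded order. Let $J$ be a normal subgroup of largest finite index. By taking intersections, we see that $J$ lies in every normal subgroup of finite index.

*Step 1: $J$ is admissible.* It is nontrivial because $G$ is infinite. It is finitely generated because it has finite index in $G$. Condition 3 holds by the choice of $J$. Finally, $J/[J,J]$ is a finitely generated abelian torsion group, so it is finite. Thus $[J,J]$ has finite index in $G$, and $[J,J]=J$.

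*Step 2: an algorithm listing distinct elements.* Fix words $y_1,\dots,y_m$ whose normal closure in $G$ is $J$. For words $v,w$:

- $v$ represents an element of $J$ if and only if $v=1$ follows from the relations of $G$ together with $y_1=\dots=y_m=1$;
- $\Theta(v,w)\ge J$ if and only if all the equations $y_i=1$ follow from the relations of $G$ together with $v=w$.

Both conditions are c.e., since $G$ is recursively presented.

Put $w_0=1$. Suppose $w_0,\dots,w_n$ have been found and represent a $J$-separated set. Search, in parallel over all words, for a word $w_{n+1}$ that represents an element of $J$ and satisfies $\Theta(w_{n+1},w_i)\ge J$ for all $i\le n$. By Theorem 3.4 the search terminates, and the enlarged set is again $J$-separated.

Since $J\ne1$, the computable sequence $w_0,w_1,\dots$ represents pairwise distinct elements. This contradicts algorithmic finiteness. ∎

**Proof of the first statement of Theorem B.** Suppose $G$ is a finitely presented Dehn monster. Write $v\approx w$ if the words $v,w$ are equal in every finite quotient of $G$. This equivalence relation contains the word problem.

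Its complement is c.e., by McKinsey's argument [McK]: list all maps from the generators to finite groups, and check the finitely many defining relations. By Theorem A, $\approx$ has infinitely many classes. This contradicts Lemma 2.1(b). ∎

**Proof of Corollary C.** We use the solution of the restricted Burnside problem, due to Zelmanov [Z1, Z2] with the reduction of Hall and Higman [HH]. It states that for all $d,n\ge1$, the orders of the finite $d$-generated groups of exponent dividing $n$ are bounded. So a finitely generated group of finite exponent has finite quotients of bounded order. By Theorem A it is not a Dehn monster. ∎

**Remark.** For an infinite finitely presented group, the proof shows that one of three procedures lists distinct elements: iterating a polynomial, searching through finite quotients, or extending a $J$-separated set. We do not claim that a successful procedure can be selected computably from the presentation.

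## 5. Rings

Here a ring is either associative (not necessarily with unit) or Lie. In both cases we write the product as $ab$.

Section 3 holds for a ring $A$ under the following dictionary.

| Groups | Rings |
|---|---|
| multiplication, inverse, $1$ | addition, negation, $0$ |
| normal subgroup, normal closure | ideal, ideal generated |
| $[K,L]$ | ideal generated by all $kl$ and $lk$ with $k\in K$, $l\in L$ |
| $G[x]$ | coproduct of $A$ with the free ring on $x$, in the same variety |

Indeed, $\Theta(a,b)$ becomes the ideal generated by $a-b$, which gives (F1). If $g\equiv h$ modulo $K$, then $\operatorname{ev}_g$ and $\operatorname{ev}_h$ agree modulo $K$ on $A$ and on $x$, hence everywhere. The ideal $I_d$ is generated by $x-d$. This gives (F2), and (F3) is immediate from the definition of $[K,L]$.

Besides (F1)–(F3), Section 3 uses only the group laws and the standard behaviour of normal subgroups under products, intersections, unions of chains and surjections. Ideals behave in the same way. So the proofs, including that of Theorem 3.4, apply word for word.

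**Proof of Theorem A for rings.** Let $A$ be infinite, recursively presented and algorithmically finite. By Lemma 2.1(a), it is polynomially periodic. The maps $x\mapsto x+a$ show that its additive group is torsion.

Suppose its finite quotients have bounded size, and let $J$ be an ideal of largest finite index. As before, $J\ne0$, $J$ lies in every ideal of finite index, and condition 3 holds. Let $b_1,\dots,b_r$ be coset representatives for $J$, and let $\bar a$ be the representative of $a\in A$.

*The ideal $J$ is finitely generated.* Let $J_0\subseteq J$ be the ideal generated by the finitely many elements $a-\bar a$, where $a$ is a generator of $A$, a difference $b_i-b_j$, or a product $b_ib_j$. The images of $b_1,\dots,b_r$ in $A/J_0$ form a subring containing the generators. So $A/J_0$ is finite, and $J_0=J$.

*The ideal $J$ is perfect.* Put $V=J/[J,J]$, and let $Y\subseteq V$ be the image of a finite set generating $J$ as an ideal. Multiplication by $a\in A$ on $V$, on either side, depends only on $\bar a$.

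If $A$ is associative, then $V$ is additively generated by the finitely many elements $y$, $b_iy$, $yb_j$, $b_iyb_j$ with $y\in Y$.

If $A$ is Lie, let $\delta_i$ be left multiplication by $b_i$ on $V$. By the Jacobi identity, $\delta_i\delta_j-\delta_j\delta_i$ is one of $\delta_1,\dots,\delta_r$. Reordering products, by induction on their length, shows that $V$ is additively generated by the elements
$$\delta_1^{n_1}\cdots\delta_r^{n_r}y\qquad(y\in Y,\ n_i\ge0).$$
Each $\delta_i$ is induced by the polynomial $b_ix$, so it has finite orbits. Hence there are only finitely many such elements.

In both cases $V$ is a finitely generated abelian torsion group, so it is finite. Therefore $[J,J]$ has finite index and equals $J$.

Thus $J$ is admissible. Step 2 of the proof for groups, in additive notation, now gives a computable sequence of pairwise distinct elements. This is a contradiction. ∎

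## 6. Expansions

An *expansion* of a group or ring $A$ is a structure $B$ obtained by adding finitely many operations and constants on the same underlying set. It is *finitely presented* if there is a finite set $\mathcal E$ of equations, which may contain universally quantified variables, such that:

- every element of $B$ is the value of a closed term;
- two closed terms have the same value exactly when their equality follows from $\mathcal E$.

For example, a group finitely presented within a finitely based variety has such an expansion, obtained by naming its generators. A finitely presented algebra over a finite field is finitely generated as a ring. It gives such an expansion of that ring, with the scalars as unary operations.

The congruence used below is the standard syntactic congruence. Related arguments appear in [Ka, KhM].

**Proof of the second statement of Theorem B.** Let $A$ be a Dehn monster or a ring as in Theorem A. Suppose that $B$ is an expansion presented by a finite set $\mathcal E$.

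Equality of closed terms in $B$ is c.e. Fix closed terms naming the generators of $A$, so that words become closed terms. Conversely, given a closed term, we can find a word with the same value by search.

Let $\varphi:A\to Q$ be a surjective homomorphism onto a finite group or ring. By the previous paragraph, $\varphi$ is computable on closed terms. For words $v,w$, put
$$v\sim w\iff\varphi(p(v))=\varphi(p(w))\ \text{ for every term } p(x) \text{ in the signature of } B.$$
This equivalence relation contains the word problem of $A$ and has c.e. complement. By Lemma 2.1(b), it has finitely many classes. Taking $p(x)=x$ shows that it has at least $|Q|$ classes.

The relation $\sim$ induces a congruence on $B$. To check that an operation respects it, change one argument at a time and name the other arguments by closed terms. So $B$ has a finite quotient with at least $|Q|$ elements, and this quotient is a model of $\mathcal E$. By Theorem A, $|Q|$ can be arbitrarily large.

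Now write $v\approx w$ if $v,w$ have the same value in every finite model of $\mathcal E$. This equivalence relation contains the word problem of $A$. Its complement is c.e. because $\mathcal E$ is finite. The finite quotients of $B$ just constructed show that it has infinitely many classes. This contradicts Lemma 2.1(b). ∎

## 7. The equality problem on non-negligible sets

Let $X$ be a finite generating set of $G$, and let $\Sigma_n$ be the set of reduced words of length $n$ in the free group $F(X)$. We follow the definitions of [MO].

A set $S\subseteq F(X)$ is *negligible* if $|S\cap\Sigma_n|/|\Sigma_n|\to0$, and *generic* if its complement is negligible. The equality problem is *decidable on $S$* if some partial algorithm for equality in $G$, correct whenever it halts, halts on all of $S\times S$.

**Lemma 7.1.** *Suppose that $|X|\ge2$ and $G$ is not free on $X$. Let $S\subseteq F(X)$ be non-negligible and let $N$ be an infinite normal subgroup of $G$. Then $S$ contains two words that are distinct in $G$ but equal in $G/N$.*

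*Proof.* Choose $k$ with $\limsup_n|S\cap\Sigma_n|/|\Sigma_n|>1/k$. Fix a nonempty cyclically reduced word $r$ that is trivial in $G$.

Choose $4|X|^2k$ nonempty reduced words that represent distinct elements of $N$ and whose lengths have the same parity. For each such word $w$, there is a letter $y\in X^{\pm1}$ such that $wy^mry^{-m}$ is reduced for every $m\ge1$, since at most three letters are excluded. Padding the words in this way, we may assume they all have the same length $L$. Among them, choose $w_1,\dots,w_k$ with a common first letter and a common last letter.

Cut each word in $\Sigma_n$ into $\lfloor n/L\rfloor$ consecutive blocks of length $L$ and a remainder. Call a block *special* if it is one of the $w_i$.

A uniformly random word in $\Sigma_n$ is generated letter by letter, each letter being uniform among those that cause no cancellation. Whatever the first $2j$ blocks are, the next two can be $z^Lw_1$ for a suitable letter $z$. This has conditional probability at least $\varepsilon=(2|X|)^{-2L}$. So the proportion of words with no special block is at most $(1-\varepsilon)^{\lfloor n/(2L)\rfloor}$, which tends to $0$.

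Replacing the first special block of a word by any of $w_1,\dots,w_k$ keeps the word reduced. It also preserves the position of the first special block. These replacements therefore partition the words having a special block into classes of size $k$.

If $S$ met each class at most once, then $|S\cap\Sigma_n|/|\Sigma_n|\le1/k+o(1)$, contrary to the choice of $k$. So $S$ contains words $aw_ib$ and $aw_jb$ with $i\ne j$. They are distinct in $G$ and equal in $G/N$. ∎

**Proof of Theorem D.** Since its word problem is undecidable, $G$ is neither cyclic nor free. So Lemma 7.1 applies to any finite generating set. Suppose a partial algorithm $\mathcal A$ decides the equality problem on a non-negligible set $S$.

We claim that a word $g$ is nontrivial in $G$ if and only if there are words $v,w$ such that:

1. $\mathcal A$ halts on $(v,w)$ and declares them distinct in $G$;
2. $v=w$ follows from the relations of $G$ together with $g=1$.

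If such words exist, then $g\ne1$ because $\mathcal A$ is correct. Conversely, if $g\ne1$, then its normal closure is infinite, and Lemma 7.1 supplies suitable $v,w\in S$.

Both conditions are c.e., so the set of nontrivial words is c.e. The set of trivial words is also c.e. Hence the word problem is decidable, a contradiction.

For a finitely presented example, let $H$ be a finitely presented group with undecidable word problem, given by the Novikov–Boone theorem, and take $G=H*\mathbb Z$. A free product of two nontrivial groups has no nontrivial finite normal subgroup. ∎
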